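\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\operatorname{E}}
\newcommand{\Var}{\operatorname{var}}
\newcommand{\prob}{\operatorname{pr}}
\newcommand{\Rset}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}\par\noindent}

\title{Approximating repeated dichotomies by infinitely divisible experiments: the exact rate $n^{-4/5}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Infinitely divisible experiments are the natural approximations to a large number of independent observations. For sums of random variables, Kolmogorov asked how accurate an infinitely divisible approximation can be made uniformly over all laws, and Arak found the order $n^{-2/3}$. For experiments in Le Cam's distance, the classical construction by Poissonization gives the order $n^{-1/2}$. We determine the optimal order for experiments with two hypotheses. The $n$-fold product of any dichotomy is within $Cn^{-4/5}$ of an infinitely divisible dichotomy, where $C$ is an absolute constant. A pair of Bernoulli laws shows that this order cannot be improved. The proof works in the log-likelihood-ratio coordinate, where it deforms the rare large jumps and corrects the frequent small ones without disturbing their arithmetic structure. It also shows that $n^{-4/5}$ is the exact order in Kolmogorov's problem for standardized sums in the stop-loss distance.
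\end{abstract}

\noindent\textbf{Keywords:} Compound Poisson approximation, Dichotomy, Infinitely divisible experiment, Le Cam distance, Stop-loss distance, Uniform limit theorem

\section{Introduction}\label{sec:intro}

Replacing an experiment by a simpler one with almost the same risks is a basic operation of asymptotic decision theory. When there are many independent observations, each carrying little information, the possible limits are the infinitely divisible experiments, which include the Gaussian and Poisson ones \citep{lecam1986,jms1985}. The case of two hypotheses, called a dichotomy, describes both the error curve of a test and the guarantee of a differentially private mechanism. In these uses the law of one observation may depend on the sample size in an arbitrary way. One therefore wants an error bound that involves the sample size alone.

For distribution functions of sums, this question was raised by \citet{kolmogorov1956}. He showed that $n$-fold convolutions approach the infinitely divisible laws uniformly over all distributions. \citet{meshalkin1960} found the exponent $2/3$ for binomial laws, up to a logarithmic factor. \citet{arak1981} proved that $n^{-2/3}$ is the exact order in general, and \citet{presman1983} obtained it for binomial laws in total variation; see \citet{arakzaitsev1988}. Compound Poisson approximation in the stop-loss distance was studied by \citet{gerber1984} and \citet{rachev1990}.

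For experiments, the standard approximation replaces the sample size $n$ by a Poisson variable. \citet{lecam1974} bounded the information in additional observations. \citet{mammen1986} showed that, under a dimensionality condition, $r$ additional observations move the experiment by $O(r/n)$. This gives an error $O(n^{-1/2})$ for Poissonization, which is the true order for some dichotomies (Section~\ref{sec:poisson}). More recently, \citet{dong2022} proved Gaussian limit theorems for products of dichotomies under moment conditions, and \citet{pandey2025} described the infinitely divisible limits in the language of differential privacy. To our knowledge, no uniform rate better than $n^{-1/2}$ has been obtained for experiments, and the optimal order has remained undetermined. Arak's theorem does not settle it. A law that approximates a log-likelihood ratio need not be the law of a log-likelihood ratio, and Le Cam's distance reacts differently to small displacements of atoms.

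We prove that the optimal order for dichotomies is $n^{-4/5}$, with no assumption on the two laws and no logarithmic factor. The split into a rare part and a centred bounded part goes back to \citet{kolmogorov1956}. Matching a variance by a lattice shift comes from the work on the binomial law cited above, and rescaling jumps to match moments is used by \citet{rachev1990}. The new ingredients are a sharp estimate for deformed jumps, obtained from convexity, and a form of the lattice shift that applies to an arbitrary bounded law. As in Meshalkin's work, the lower bound rests on the fact that a shift must be an integer. We extract this fact from Le Cam's distance by two explicit nonnegative test functions.

\section{Methods}\label{sec:methods}

\subsection{Statistical framework}

A dichotomy $\cE=(P,Q)$ is a pair of probability measures on a standard Borel space, with densities $p$ and $q$. We write $\cE^n=(P^n,Q^n)$. The Le Cam distance $\Delta(\cE,\cE')$ is the infimum of those $\varepsilon$ for which each pair can be mapped by a Markov kernel to within $\varepsilon$ of the other in $L_1$ norm. By \citet{torgersen1970},
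\begin{equation}\label{eq:torg}
\Delta(\cE,\cE')=2\sup_{0<\pi<1}|b_{\cE}(\pi)-b_{\cE'}(\pi)|,
\qquad b_{\cE}(\pi)=\int\min\{(1-\pi)p,\pi q\}.
\end{equation}
A dichotomy is infinitely divisible if, for every $j$, it is at distance zero from the $j$th power of some dichotomy. The quantity of interest is
\[
\Psi_n=\sup_{\cE}\ \inf\{\Delta(\cE^n,\cD):\cD\text{ infinitely divisible}\}.
\]
Throughout, $a\lesssim b$ and $a=O(b)$ refer to absolute constants, and $a\asymp b$ means $a\lesssim b\lesssim a$. We write $\widehat F(\tau)=\int e^{i\tau x}\dd F$ and $M_F(\theta)=\int e^{\theta x}\dd F$. Where convenient, a random variable stands for its law.

\subsection{The log-ratio coordinate}

Let $m_{\cE}$ be the image of the measure with density $\sqrt{pq}$ under the map $x=\log(q/p)$. It satisfies
\begin{equation}\label{eq:adm}
\int e^{-x/2}\dd m\le1,\qquad\int e^{x/2}\dd m\le1 .
\end{equation}
We call a measure $m$ on $\Rset$ \emph{admissible} if \eqref{eq:adm} holds. Every admissible measure comes from a dichotomy: take $P=e^{-x/2}m$ and $Q=e^{x/2}m$, and put the missing masses at $-\infty$ and $+\infty$, respectively.

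Let $\kappa(x)=e^{-|x|/2}$. With $s=\log\{(1-\pi)/\pi\}$ we have $b_{\cE}(\pi)=(\kappa*m_{\cE})(s)/\{2\cosh(s/2)\}$. Hence \eqref{eq:torg} becomes
\begin{equation}\label{eq:Delta}
\Delta(\cE,\cE')=\sup_{s\in\Rset}\frac{|\kappa*(m_{\cE}-m_{\cE'})(s)|}{\cosh(s/2)}.
\end{equation}
Since $\kappa/4-\kappa''$ is the unit mass at zero, this distance vanishes only if $m_{\cE}=m_{\cE'}$. Products of dichotomies correspond to convolutions, and convolution roots of admissible measures are admissible. Thus $\cE$ is infinitely divisible exactly when $m_{\cE}$ is a nonnegative multiple of an infinitely divisible law.

\subsection{The stop-loss distance}

For laws with finite means, let
\[
d(F,G)=\sup\Bigl\{\Bigl|\int\varphi\dd(F-G)\Bigr|:\ \varphi\text{ convex and $1$-Lipschitz}\Bigr\}.
\]
It suffices to take $\varphi$ smooth. This metric scales linearly and does not increase when both laws are convolved with a third. The function $\kappa$ is a difference of two convex $\tfrac12$-Lipschitz functions, so
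\begin{equation}\label{eq:kd}
\sup_s|\kappa*(F-G)(s)|\le d(F,G).
\end{equation}
If the means agree, then $d(F,G)=2\sup_s|\int(x-s)_+\dd(F-G)|$, which is twice the usual stop-loss distance. If the variances are also finite, Fourier inversion gives
\begin{equation}\label{eq:fourier}
d(F,G)\le\frac1\pi\int_{\Rset}\frac{|\widehat F(\tau)-\widehat G(\tau)|}{\tau^2}\dd\tau .
\end{equation}

\section{Exact Rate of Approximation}\label{sec:results}

A Poisson number of jumps has a larger variance than a binomial number with the same mean. We remove the excess in two ways. For rare jumps, we shorten each jump slightly and restore the mean by a drift.

\begin{lemma}[Rare summands]\label{lem:rare}
Let $0<p\le1/4$ and $\lambda=np$. Let $V,V_1,V_2,\ldots$ be independent and identically distributed with mean $\mu$, and put $\sigma^2=\lambda\E V^2<\infty$. Let $K\sim\mathrm{Bin}(n,p)$ and $N\sim\mathrm{Poisson}(\lambda)$ be independent of them, and define
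\[
Z=\sum_{i\le K}V_i,\qquad
\widetilde Z=\sum_{i\le N}\Bigl(V_i-\frac{p\mu}2\Bigr)+\frac{p\lambda\mu}2 .
\]
Then $d(Z,\widetilde Z)\lesssim\sigma\{p^{3/2}+(p/n)^{1/2}\}$.
\end{lemma}

For frequent jumps this deformation would move the atoms of the sum too far. Instead, we replace part of the Poisson intensity by an integer number of copies of one well-chosen jump.

\begin{lemma}[Bounded summands]\label{lem:bounded}
Let $t>0$ and $n\ge t^5$. Let $U,U_1,\ldots,U_n$ be independent and identically distributed with $\Var U=1/n$ and $|U-\E U|\le1/t$. There is an infinitely divisible law $G$ such that
\[
d(U_1+\cdots+U_n,G)\lesssim t^{-4},\qquad
|\log M_G(\theta)-n\log M_U(\theta)|\lesssim\theta^4t^{-4}\quad(|\theta|\le t/2).
\]
\end{lemma}

For a standardized sum with about $t^2$ jumps of size $1/t$, the two bounds are of order $t/n$ and $t^{-4}$. They meet at $t=n^{1/5}$. The following theorems show that this balance gives the correct order for all laws.

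\begin{theorem}[Sums]\label{thm:sums}
There are absolute constants $C,c>0$ and $n_0$ with the following properties.

\noindent(i) For every $n\ge1$ and every law $F$ with variance $\sigma^2/n$, there is an infinitely divisible law $G$ with $d(F^{*n},G)\le C\sigma n^{-4/5}$.

\noindent(ii) For every $n\ge n_0$ there is a two-point law $F$ with variance at most $1/n$ such that $d(F^{*n},G)\ge cn^{-4/5}$ for every infinitely divisible $G$ with finite mean.
\end{theorem}

\begin{theorem}[Dichotomies]\label{thm:main}
There are absolute constants $C,c>0$ and $n_0$ such that
\[
c\,n^{-4/5}\le\Psi_n\le C\,n^{-4/5}\qquad(n\ge n_0).
\]
The lower bound holds already for a pair of Bernoulli laws.
\end{theorem}

The lemmas are proved in Sections~\ref{sec:S1} and~\ref{sec:S2} of the Supplementary Material. The upper bounds are proved in Section~\ref{sec:S3} and the lower bounds in Section~\ref{sec:S4}.

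\section{Applications}\label{sec:appl}

\subsection{Comparison with Poissonization}\label{sec:poisson}

Let $P$ and $Q$ be Bernoulli laws with parameters $1/n$ and $2/n$. Then $m_{\cE}$ has one atom at $x_0=\log\{(n-2)/(n-1)\}$ and one at $\log2$. Evaluate \eqref{eq:Delta} at $s=nx_0$, comparing $\cE^n$ with the experiment that has a $\mathrm{Poisson}(n)$ sample size.

In both measures, the samples with $j$ successes have mass $e^{-3/2}2^{j/2}/j!$, up to a total error $O(1/n)$. For a fixed sample size they form one atom, which Poissonization spreads over a width of order $n^{-1/2}$. For $j\ge1$ the kernel is smooth near this atom, and the total cost is $O(1/n)$. For $j=0$ the atom lies at the corner of the kernel, and the cost is of order $n^{-1/2}$. Poissonization therefore misses the optimal uniform rate by a factor $n^{3/10}$.

\subsection{Composition of private mechanisms}

The privacy profile of a dichotomy is $\delta_{\cE}(s)=\sup_A\{Q(A)-e^sP(A)\}$. The $n$-fold composition of a mechanism is governed by the profile of $\cE^n$ \citep{dong2022}. We have $\delta_{\cE}(s)=1-(1+e^s)b_{\cE}\{1/(1+e^s)\}$. By Theorem~\ref{thm:main}, every $\cE$ thus has an infinitely divisible $\cD$ with
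\[
|\delta_{\cE^n}(s)-\delta_{\cD}(s)|\lesssim(1+e^s)\,n^{-4/5}\qquad(s\in\Rset),
\]
and the exponent is optimal. For identical factors, this gives the sharp uniform accuracy of the class of infinitely divisible baselines proposed by \citet{pandey2025}.

\section{Conclusion}

We have shown that the uniform distance from $n$-fold products of dichotomies to the infinitely divisible dichotomies has exact order $n^{-4/5}$. The same order holds for standardized sums in the stop-loss distance. It is smaller than Arak's order because convex test functions allow a lattice to be deformed at a small cost.

Two questions remain. First, our upper bound covers only two hypotheses. The lower bound holds for every larger parameter set, by restriction to two of its points, but we have not proved a matching upper bound there. Second, the proof uses exchangeability, so products of different dichotomies need a further argument.

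\clearpage
\section*{Supplementary Material}
\setcounter{section}{0}\setcounter{equation}{0}
\renewcommand{\thesection}{S\arabic{section}}
\renewcommand{\theequation}{S\arabic{equation}}

\section{Rare summands}\label{sec:S1}

\begin{proof}[Proof of Lemma~\ref{lem:rare}]
Put $\eta=p/2$ and $\nabla h(k)=h(k+1)-h(k)$.

\step{Step 1: Expansion of the binomial law.}
We use the Charlier expansion, as in \citet{shorgin1977} and \citet{zacharovas2010}. For $\|h\|^2=\E h(N)^2<\infty$, Parseval's identity for Charlier polynomials gives
\begin{equation}\label{eq:charlier}
\sum_{j\ge0}\frac{\lambda^j}{j!}\{\E\nabla^jh(N)\}^2=\|h\|^2,\qquad
\E h(K)=\sum_{j\ge0}a_j\E\nabla^jh(N),
\end{equation}
where $\sum_ja_jz^j=(1+pz)^ne^{-\lambda z}$. Here $a_0=1$, $a_1=0$ and $a_2=-\eta\lambda$. Since $|(1+w)e^{-w}|\le e^{|w|^2/2}$, Cauchy's estimate gives $|a_j|\le(enp^2/j)^{j/2}$. Hence $\sum_{j\ge3}a_j^2j!/\lambda^j\le\sum_{j\ge3}(ep)^j\lesssim p^3$, and
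\begin{equation}\label{eq:binexp}
\E h(K)=\E h(N)-\eta\lambda\E\nabla^2h(N)+O(p^{3/2}\|h\|).
\end{equation}

\step{Step 2: Interpolation.}
Let $\varphi$ be smooth and convex with $|\varphi'|\le1$ and $\varphi(0)=0$. For $0\le u\le\eta$ put
\[
V_i^u=V_i-u\mu,\qquad W_u(k)=\sum_{i\le k}V_i^u-\lambda\E V^u,\qquad h_u(k)=\E\varphi\{W_u(k)\}.
\]
We have $\lambda\E(V^u)^2\le\sigma^2$, so $\|h_u\|\le\sigma$. Also $\partial_uh_u(k)=-\mu(k-\lambda)\E\varphi'\{W_u(k)\}$, so $\|\partial_uh_u\|\le\sigma$. Define
\[
\Phi(u)=\E h_u(N)-(\eta-u)\lambda\E\nabla^2h_u(N).
\]
Then $\Phi(\eta)=\E\varphi(\widetilde Z-\lambda\mu)$. By \eqref{eq:binexp}, $\Phi(0)=\E\varphi(Z-\lambda\mu)+O(\sigma p^{3/2})$.

By \eqref{eq:charlier}, $\lambda|\E\nabla^2\partial_uh_u(N)|\lesssim\sigma$. We also have the Poisson identity $\lambda\E\nabla h(N)=\E\{(N-\lambda)h(N)\}$, and $|\E V^u-\mu|\E|N-\lambda|\le\eta\sigma$. Together these give
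\begin{equation}\label{eq:Phiprime}
\Phi'(u)=\E\bigl[(N-\lambda)T\{W_u(N)\}\bigr]+O(\eta\sigma),
\end{equation}
where $T(w)=\E\{\varphi(w+V^u)-\varphi(w)-V^u\varphi'(w)\}\ge0$.

\step{Step 3: The convexity bound.}
Let $N'$ be Poisson with any mean $\lambda'>0$. Let $\Sigma=\sum_{i\le N'}V_i^u$ and $W=W_u(N')$, and take $V^u$ independent of these. Convexity and Mecke's formula give
\[
\lambda'\E T(W)\le\lambda'\E[V^u\{\varphi'(W+V^u)-\varphi'(W)\}]
=\E\{(\Sigma-\E\Sigma)\varphi'(W)\}\le\sigma(\lambda'/\lambda)^{1/2}.
\]
Suppose that $\lambda\ge1$. Then $|N-\lambda|\le\sqrt\lambda\sum_{\pm}e^{\pm(N-\lambda)/\sqrt\lambda}$. Each exponential weight turns the law of $N$ into at most $e$ times the Poisson law with mean $\lambda'=\lambda e^{\pm1/\sqrt\lambda}\asymp\lambda$. Since $T\ge0$, it follows that
\[
\E\bigl[|N-\lambda|\,T\{W_u(N)\}\bigr]\lesssim\sigma/\sqrt\lambda .
\]
For $\lambda<1$ the same bound follows from $T\le2\sigma/\sqrt\lambda$ and $\E|N-\lambda|\le2$. Integrating \eqref{eq:Phiprime} gives $|\Phi(\eta)-\Phi(0)|\lesssim\sigma(p/\sqrt\lambda+p^2)$, which proves the lemma.
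\end{proof}

\section{Bounded summands}\label{sec:S2}

\begin{proof}[Proof of Lemma~\ref{lem:bounded}]
Let $t_0$ be a large absolute constant. If $t\le t_0$, let $G$ be the law of $n\E U$ plus the sum of a $\mathrm{Poisson}(n)$ number of copies of $U-\E U$. The distance is then at most $2$. For $|\theta|\le t/2$, the number $z=\E e^{\theta(U-\E U)}-1$ lies in $[0,\theta^2/n]$, so $0\le nz-n\log(1+z)\le\theta^4$. This proves the lemma for $t\le t_0$.

Now let $t>t_0$. Translate $U$ so that $0$ is a median. Then $|U|\le2/t$ and $1\le n\E U^2\le2$.

\step{Step 1: Decay of the characteristic function.}
With $U'$ an independent copy of $U$, put
\[
\chi(\tau)=\tfrac n2\E\{1-\cos\tau(U-U')\},\qquad L(T)=n\E\min(1,T^2U^2).
\]
The function $L$ is nondecreasing, and $t^2/4\le L(T)\le2T^2$ for $T\ge t/2$. Given $U$, we have $UU'\le0$ with probability at least $1/2$, and in that case $|U-U'|\ge|U|$. This has two consequences. First,
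\begin{equation}\label{eq:G}
\chi(\tau)\gtrsim\tau^2\,n\E(U^2;|U|\le r')\qquad\text{if }\prob(|U|>r')\le\tfrac14\text{ and }|\tau|r'\le1 .
\end{equation}
In particular, $\chi(\tau)\gtrsim\tau^2$ for $|\tau|\le t/2$. Second,
\begin{equation}\label{eq:E}
\int_{|\tau|\le T}e^{-\chi/4}\dd\tau\lesssim\frac{T}{\sqrt{L(T)}},\qquad
\int_{|\tau|>T}\frac{e^{-\chi/4}}{\tau^2}\dd\tau\lesssim\frac1{T\sqrt{L(T)}} .
\end{equation}
The first bound is an instance of an inequality of \citet{esseen1968}: for a finite measure $\Pi$,
\[
\int_{-T}^T\exp\Bigl\{-\int(1-\cos\tau x)\,\Pi(\mathrm dx)\Bigr\}\dd\tau
\lesssim T\Bigl\{\int\min(1,T^2x^2)\,\Pi(\mathrm dx)\Bigr\}^{-1/2}.
\]
Jensen's inequality reduces this to the elementary case of a point mass. The second bound in \eqref{eq:E} follows from the first by summing over dyadic ranges.

\step{Step 2: Choice of the centre.}
Let $q(\ell)=\min\{r\ge0:n\prob(|U|>r)\le\ell\}$. If $q(\ell)>0$, then $n\prob\{|U|\ge q(\ell)\}\ge\ell$, so $q(\ell)^2\le2/\ell$. Put
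\[
r=\max\bigl[q(t^4),\min\{t^{-5/2},q(t^3)\}\bigr],\qquad p=\prob(|U|>r).
\]
Directly from the definition,
\begin{equation}\label{eq:r}
np\le t^4;\qquad r\ge t^{-5/2}\ \text{ or }\ np\le t^3;\qquad
r/\sqrt{L(1/r)}\lesssim t^{-4}\ \text{ if }r>0 .
\end{equation}
For the last assertion, either $r=q(t^4)\lesssim t^{-2}$ and $L(1/r)\ge t^4$, or $r\le t^{-5/2}$ and $L(1/r)\ge t^3$. Note that $p\le1/t$.

We distinguish two cases. In \emph{Case I}, $n\E(U^2;|U|\le r)\ge1/2$, and we put $a=\E U$. Otherwise we are in \emph{Case II}, and we put $a=\E(U\mid|U|\le r)$. Let
\[
Y=U-a,\qquad\mu=\E Y,\qquad z(\tau)=\E e^{i\tau Y}-1,\qquad\psi=-n\operatorname{Re}z .
\]
In both cases $|Y|\le4/t$, $n\E Y^2\lesssim1$ and $|\mu|\le(p\E Y^2)^{1/2}\lesssim t^2/n$. Moreover, $\psi\ge\chi$ and $|1+z|^n\le e^{-\chi}$.

We shall let $G$ be the translate by $na$ of a law with characteristic function $g=\exp(nz+H)$. In Case I we take $H=0$. Steps 3 and 4 construct $H$ in Case II.

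\step{Step 3: Choice of a block of jumps in Case II.}
Since $0$ is a median, $|a|\le r/\{2(1-p)\}\le2r/3$. Hence $|U|/3\le|Y|\le2|U|$ on $\{|U|>r\}$. The measure $\Pi=n\prob(Y\in\cdot\,,|U|>r)$ has mass at most $t^4$, and $\int y^2\dd\Pi\ge1/18$.

Partition $\Rset\setminus\{0\}$ into the blocks $I=\pm(\rho,3\rho/2]$, where $\rho$ ranges over the integer powers of $3/2$. Only blocks with $\rho\le4/t$ carry mass. Choose a block that maximizes $\Pi(I)\rho$, and for this block write
\[
\lambda=\Pi(I),\qquad M=\lambda\rho,\qquad w=\lambda\rho^2 .
\]
We claim that
\begin{equation}\label{eq:block}
M\gtrsim t,\qquad t^2\lesssim\lambda\le t^4,\qquad n|\mu|\lesssim M\log t,\qquad t^{-3/2}\lesssim w\lesssim1 .
\end{equation}
Summing over the blocks gives $\int y^2\dd\Pi\lesssim M/t$, which proves the first two assertions. Next, $n|\mu|\le\int|y|\dd\Pi$. The blocks with $\rho<t^{-4}$ contribute $O(1)$ to this integral, and each of the $O(\log t)$ others contributes $O(M)$. Clearly $w\le n\E Y^2\lesssim1$. If $r\ge t^{-5/2}$, then $\rho\gtrsim r$ and $w=M\rho\gtrsim t^{-3/2}$. Otherwise $\lambda\le t^3$ by \eqref{eq:r}, and $w=M^2/\lambda\gtrsim1/t$. This proves \eqref{eq:block}.

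\step{Step 4: The correction in Case II.}
With large absolute constants $C_0$ and $C_1$, define the integers
\[
N=\lceil C_0/w\rceil\ge15,\qquad J=\bigl\lceil2(n\mu^2+C_1|\mu|M)/\rho^2\bigr\rceil .
\]
By \eqref{eq:block}, and since $t_0$ is large,
\begin{equation}\label{eq:J}
N\rho\asymp1/M\lesssim1/t,\qquad J\lesssim1+\lambda^2(\log t)^2/n,\qquad J\le\lambda/2 .
\end{equation}
Let $V$ have the law $\Pi|_I/\lambda$ and characteristic function $v$. For a point $b\in I$, to be chosen in Step 7, put
\begin{gather*}
H(\tau)=J\{i\tau b+v(\tau)(e^{-i\tau b}-1)\}+\alpha_+A(\tau b)+\alpha_-A(-\tau b),\\
A(\vartheta)=e^{iN\vartheta}-1+N(e^{-i\vartheta}-1),
\end{gather*}
where $\alpha_\pm\ge0$. We have
\[
nz+Jv(e^{-i\tau b}-1)=\{nz-J(v-1)\}+J(ve^{-i\tau b}-1).
\]
Since $J\le\lambda/2$, the first term on the right is a compound Poisson exponent whose L\'evy measure is at least half that of $nz$. Thus $g$ is an infinitely divisible characteristic function, and $|g|\le e^{-\psi/2}\le e^{-\chi/2}$.

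Let $R=nz-n\log(1+z)$, defined wherever $|z|\le1/2$. There we have $g=(1+z)^ne^{R+H}$. We choose $\alpha_\pm$ so that $R+H=O(\tau^4)$ at zero. Neither $R$ nor $H$ has a constant or linear term. The coefficients of $(i\tau)^2/2$ and $(i\tau)^3/6$ in $R$ are $n\mu^2$ and $c_3=n\mu(3\E Y^2-2\mu^2)=O(|\mu|)$. With $D_j=\E\{V^j-(V-b)^j\}$, we therefore need
\begin{align*}
(\alpha_++\alpha_-)(N^2+N)b^2&=JD_2-n\mu^2,\\
(\alpha_+-\alpha_-)(N^3-N)b^3&=JD_3-c_3 .
\end{align*}
Since $|V-b|\le\rho/2$, we have $3\rho^2/4\le D_2\le9\rho^2/4$ and $|D_3|\le7\rho^3/2$. Hence
\[
\frac{|JD_3-c_3|}{(N-1)|b|}\le\frac{J\rho^2}4+C_1|\mu|M\le JD_2-n\mu^2 .
\]
The system thus has a nonnegative solution, and this solution satisfies $\alpha_\pm N^2\lesssim J$.

\step{Step 5: Low frequencies.}
For complex $|\tau|\le t$ we have $z=i\tau\mu+O(t^2/n)=O(t^3/n)$. Since $n\ge t^5$,
\[
R=\tfrac n2z^2+O(n|z|^3)=-\tfrac n2\mu^2\tau^2+O(t^3|\mu|+t^4/n+t^9/n^2)=-\tfrac n2\mu^2\tau^2+O(1).
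\]
By Cauchy's estimates, the Taylor remainder of $R$ after order three is $O(|\tau|^4t^{-4})$ for $|\tau|\le t/2$.

In Case II, $H$ is the integral of $e^{i\tau y}-1-i\tau y$ against a signed measure on $|y|\lesssim1/t$. By \eqref{eq:block} and \eqref{eq:J}, the fourth absolute moment of this measure is $O(JN^2\rho^4)=O(J/\lambda^2)=O(t^{-4})$. In Case I, $\mu=0$, so $R$ has no terms below order four. In both cases,
\[
|R(\tau)+H(\tau)|\lesssim|\tau|^4t^{-4}\qquad(\tau\in\mathbb C,\ |\tau|\le t/2).
\]
Taking $\tau=-i\theta$ proves the second assertion of the lemma.

For the first assertion, by \eqref{eq:fourier}, we must bound the integral of $|g-(1+z)^n|/\tau^2$. We use $|e^\zeta-e^{\zeta'}|\le|\zeta-\zeta'|\max(|e^\zeta|,|e^{\zeta'}|)$. Since $\chi\gtrsim\tau^2$ for $|\tau|\le t/2$, this range contributes $O(t^{-4})$.

\step{Step 6: High frequencies, and Case I.}
Let $c_0\le1/2$ be a small absolute constant. The range $|\tau|>c_0/r$ is empty if $r=0$. Otherwise it contributes $O(t^{-4})$, by \eqref{eq:E}, \eqref{eq:r} and $L(c_0/r)\ge c_0^2L(1/r)$.

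There remains the range $\mathcal M=\{t/2<|\tau|\le c_0/r\}$. In Case I, \eqref{eq:G} with $r'=r$ gives $\chi\gtrsim\tau^2$ on $\mathcal M$, which finishes that case.

\step{Step 7: Middle frequencies in Case II.}
On $\mathcal M$ we have $\psi/n\le|z|\le2c_0+2p$. We use $\E(Y;|U|\le r)=0$ and $|\sin x-x|\lesssim1-\cos x$ for $|x|\le1$. Together with the Cauchy--Schwarz inequality on $\{|U|>r\}$, these give $|\operatorname{Im}z|\lesssim\psi/n+(p\psi/n)^{1/2}$. Hence $n|z|^2\lesssim\psi^2/n+p\psi$. For $c_0$ small and $t_0$ large this implies $n|z|^2\le\psi$. Since $\chi=\psi-n|z|^2/2$, we obtain
\begin{equation}\label{eq:mid}
\psi\le2\chi,\qquad|R|\lesssim\chi^2/n+p\chi\qquad\text{on }\mathcal M .
\end{equation}

Let $T=2^jt$ with $j\ge0$, and let $T/2<|\tau|\le T$. We claim that
\begin{equation}\label{eq:p}
p\lesssim t^{-2}\{1+\chi(\tau)\}+\min\{t^4,L(T)\}/n .
\end{equation}
This is clear if $np\le t^3$. Otherwise $r\ge t^{-5/2}$. The probability that $|U|>\max(r,1/T)$ is at most the last term of \eqref{eq:p}. If $1/T>r$, then \eqref{eq:G} gives
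\[
\prob(r<|U|\le1/T)\le r^{-2}\E(U^2;|U|\le1/T)\lesssim\frac{\chi(\tau)}{n\tau^2r^2}\lesssim t^{-2}\chi(\tau).
\]
This proves \eqref{eq:p}. Now \eqref{eq:E}, \eqref{eq:mid} and the bounds on $L$ yield
\begin{align*}
\int_{\mathcal M}|R|\frac{e^{-\chi/2}}{\tau^2}\dd\tau
&\lesssim\sum_T\frac{t^{-2}+\min\{t^4,L(T)\}/n}{T\sqrt{L(T)}}\\
&\lesssim t^{-4}+\sum_T\frac{\min(t^2,T)}{nT}\lesssim t^{-4}+\frac{\log t}n\lesssim t^{-4}.
\end{align*}

Next let $\vartheta\in[-\pi,\pi)$ be the residue of $\tau b$ modulo $2\pi$. Since $J$ is an integer, $e^H=e^{\widetilde H}$, where
\[
\widetilde H=J\{i\vartheta+e^{-i\vartheta}-1+(v-1)(e^{-i\vartheta}-1)\}+\alpha_+A(\vartheta)+\alpha_-A(-\vartheta).
\]
We have $|v-1|^2\le2(1-\operatorname{Re}v)$ and $|A(\vartheta)|\lesssim N^2\vartheta^2$. Therefore
\[
|\widetilde H|\lesssim J\{(1-\cos\tau b)+(1-\operatorname{Re}v)\}.
\]
Average the right side over $b$ with the law of $V$. The result is $2J(1-\operatorname{Re}v)\le2J\psi/\lambda$. Hence some $b\in I$ satisfies
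\[
\int_{\mathcal M}|\widetilde H|\frac{e^{-\chi/2}}{\tau^2}\dd\tau
\lesssim\frac J\lambda\int_{\mathcal M}\frac{e^{-\chi/4}}{\tau^2}\dd\tau .
\]
For $\tau\in\mathcal M$ with $|\tau|\le1/\rho$, we have $2\chi\ge\lambda(1-\operatorname{Re}v)\gtrsim w\tau^2\gtrsim\sqrt t$, so this part is $O(t^{-4})$. Since $L(1/\rho)\ge\lambda/4$, \eqref{eq:E} bounds the part $|\tau|>1/\rho$ by a constant times
\[
J\rho\lambda^{-3/2}\lesssim\rho\lambda^{-3/2}+\sqrt w\,(\log t)^2/n\lesssim t^{-4}.
\]
Finally, $|g-(1+z)^n|\le(|R|+|\widetilde H|)e^{-\chi/2}$ on $\mathcal M$, and all earlier bounds are uniform in $b$. The lemma follows.
\end{proof}

\section{Upper bounds}\label{sec:S3}

\begin{proof}[Proof of Theorem~\ref{thm:sums}(i)]
We may assume that $\sigma=1$. We may also assume that $n$ is large, since the point mass at the mean is within distance $1$ of $F^{*n}$. Put $\varepsilon=n^{-4/5}$. Translate $X\sim F$ so that $0$ is a median; then $n\E X^2\le2$.

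\step{Step 1: Choice of the threshold.}
Let $s(r)^2=n\E(X^2;|X|\le r)$ and $\delta=\sup\{r\ge0:r^4\le\varepsilon s(r)^3\}$. By monotonicity $\delta^4\le\varepsilon s(\delta)^3$, so $\delta\lesssim n^{-1/5}$. For $r>\delta$ we have $s(r)^2\le\min(r^{8/3}\varepsilon^{-2/3},2)$. Summing over the powers of two $r>\delta$ gives
\[
n\prob(|X|>\delta)\lesssim\sum_r\frac{s(r)^2}{r^2}
\lesssim\sum_r\min(r^{2/3}\varepsilon^{-2/3},r^{-2})\lesssim\varepsilon^{-1/2}.
\]
Thus $p=\prob(|X|>\delta)\lesssim n^{-3/5}$.

Let $U$ and $V$ have the laws of $X$ given $|X|\le\delta$ and given $|X|>\delta$, respectively. If $p=0$, all terms involving $V$ below are absent. Put $n'=n-\lfloor np\rfloor$ and $s^2=n'\Var U\lesssim1$. Both $\prob(U\ge0)$ and $\prob(U\le0)$ are at least $1/3$, so Chebyshev's inequality gives $\E U^2\le4\Var U$. Hence $s(\delta)\lesssim s$ and $\delta^4\lesssim\varepsilon s^3$.

Now translate $X$, $U$ and $V$ by a common constant so that $\E U=0$. After this, $|U|\le2\delta$ and still $n\E X^2\lesssim1$.

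\step{Step 2: Decoupling.}
The law $F^{*n}$ is that of $Z+S_{n-K}$. Here $K$ and $Z$ are as in Lemma~\ref{lem:rare}, and the sums $S_j=U_1+\cdots+U_j$ are independent of them. For smooth convex $\varphi$ with $|\varphi'|\le1$, convexity and exchangeability give
\[
0\le\E\varphi(S_j)-\E\varphi(S_{j-1})\le\E\{U_j\varphi'(S_j)\}
=\frac1j\E\{S_j\varphi'(S_j)\}\le\Bigl(\frac{\Var U}j\Bigr)^{1/2}.
\]
Summation gives $d(S_j,S_{n'})\le2(\Var U)^{1/2}|\sqrt j-\sqrt{n'}|\lesssim|j-n'|/n$. Conditioning on $(K,Z)$, we obtain
\[
d(Z+S_{n-K},Z+S_{n'})\lesssim(\sqrt{np}+1)/n\lesssim\varepsilon .
\]

\step{Step 3: Approximation of the two parts.}
Lemma~\ref{lem:rare} gives $d(Z,\widetilde Z)\lesssim n^{-9/10}+n^{-4/5}$. If $s=0$, let $G_0$ be the point mass at zero. Otherwise apply Lemma~\ref{lem:bounded} to $n'$ copies of $U/s$, with
\[
t=\min\{s/(2\delta),(n')^{1/5}\},
\]
and scale back. This gives an infinitely divisible law $G_0$ with
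\[
d(S_{n'},G_0)\lesssim st^{-4}\lesssim\delta^4/s^3+s\varepsilon\lesssim\varepsilon .
\]
The convolution $G$ of $G_0$ with the law of $\widetilde Z$ is the required law.
\end{proof}

We record one more property of this construction. For general $\sigma$ we have $s/t\lesssim\sigma n^{-1/5}$. Lemma~\ref{lem:bounded} therefore gives, with an absolute constant $c>0$,
\begin{equation}\label{eq:mgf0}
|\log M_{G_0}(\theta)-n'\log M_U(\theta)|\lesssim\theta^4\sigma^4n^{-4/5}\qquad(\sigma|\theta|\le cn^{1/5}).
\end{equation}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
Let $n$ be large and let $\beta$ be the mass of $m_{\cE}$. If $\beta^n\le1/n$, then by \eqref{eq:Delta} the dichotomy with $m=0$ is within $1/n$ of $\cE^n$. Otherwise write $m_{\cE}=\beta F$, let $X\sim F$, and put $\Lambda=1-n\log\beta\in[1,1+\log n]$. By \eqref{eq:adm},
\begin{equation}\label{eq:cosh}
\E\{\cosh(X/2)-1\}\lesssim\Lambda/n .
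\end{equation}
In particular $n\E X^2\lesssim\Lambda$. The law $G$ constructed above satisfies $d(F^{*n},G)\lesssim\Lambda n^{-4/5}$.

To restore admissibility, we show that
\begin{equation}\label{eq:xi}
\xi:=\max_{\theta=\pm1/2}|\log M_G(\theta)-n\log M_F(\theta)|\lesssim\Lambda^2n^{-4/5}.
\end{equation}
This quantity is translation invariant, so we may take $\E U=0$. The translation has size $O(\sqrt{\Lambda/n})$ and preserves \eqref{eq:cosh}. With $\mu=\E V$, put
\[
u=M_U(\theta)-1,\qquad v=p\{M_V(\theta)-1\},\qquad x=p\theta\mu .
\]
The numbers $(1-p)u$ and $v-x$ are nonnegative, and their sum is $\E(e^{\theta X}-1-\theta X)\lesssim\Lambda/n$. Also $|x|\le(p\E X^2)^{1/2}\lesssim\sqrt\Lambda\,n^{-4/5}$. Taylor expansion and \eqref{eq:mgf0} now give
\begin{align*}
n\log M_F(\theta)&=n\log\{1+(1-p)u+v\}=n(1-p)u+nv-\tfrac12nx^2+O(\Lambda^2n^{-4/5}),\\
\log M_{\widetilde Z}(\theta)&=n(p+v)e^{-x/2}-np+\tfrac12npx=nv-\tfrac12nx^2+O(\Lambda^2n^{-4/5}),\\
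\log M_{G_0}(\theta)&=n(1-p)u+O(\Lambda^2n^{-4/5}).
\end{align*}
This proves \eqref{eq:xi}.

The measure $e^{-\xi}\beta^nG$ is admissible, so it defines an infinitely divisible dichotomy $\cD$. By \eqref{eq:Delta} and \eqref{eq:kd},
\[
\Delta(\cE^n,\cD)\le\beta^n\{d(F^{*n},G)+\xi\}\lesssim e^{-\Lambda}\Lambda^2n^{-4/5}\lesssim n^{-4/5}.\qedhere
\]
\end{proof}

\section{Lower bounds}\label{sec:S4}

\begin{proof}[Proof of Theorem~\ref{thm:sums}(ii) and of the lower bound in Theorem~\ref{thm:main}]
Let $n$ be large, $t=n^{1/5}$ and $p=t^{-3}$. Let $F$ be the law of $X=x_0+B/t$, where $B$ is Bernoulli with parameter $p$ and $e^{x_0}=\E e^{-B/(2t)}/\E e^{B/(2t)}$. Then $\E e^{X/2}=\E e^{-X/2}$; call this number $1/\beta$. The measure $\beta F$ is $m_{\cE}$ for a pair $\cE$ of Bernoulli laws. Put $m=\beta^nF^{*n}$.

We have $n\Var X=1-p$, $n\E X=O(1/t)$ and $\beta^n\asymp1$. For each fixed $\theta$, the integral $\int e^{\theta x}\dd m$ is bounded in $n$. Define $\ell>0$ by $e^{\ell^2/2}=t^{1/20}$. Taylor expansion and periodicity give
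\begin{equation}\label{eq:mhat}
\widehat m(\omega+\tau)=\beta^ne^{i\omega nx_0}e^{-\tau^2/2}\{1+O(\ell^3/t)\}\qquad(\omega\in\{0,2\pi t\},\ |\tau|\le\ell).
\end{equation}

Let $\varepsilon=ct^{-4}$ with $c\le1$. Suppose that one of the following holds:
\begin{itemize}
\item[(a)] $\Delta(\cE^n,\cD)\le\varepsilon$ for an infinitely divisible $\cD$, in which case we put $\nu=m_{\cD}$;
\item[(b)] $d(F^{*n},G)\le\varepsilon$ for an infinitely divisible $G$, in which case we put $\nu=\beta^nG$.
\end{itemize}
We derive a contradiction for small $c$. The implied constants below do not depend on $c$.

\step{Step 1: A preliminary bound.}
Every Schwartz function satisfies $\varphi=\kappa*(\varphi/4-\varphi'')$. By \eqref{eq:Delta} or \eqref{eq:kd},
\begin{equation}\label{eq:test}
\Bigl|\int\varphi\dd(\nu-m)\Bigr|\le\varepsilon\int|\varphi(s)/4-\varphi''(s)|\cosh(s/2)\dd s .
\end{equation}
Let $e^{s_0}=t^{1/20}$, so that $\int_{|x|>s_0}e^{|x|/2}\dd m\lesssim t^{-4}$. We claim that $\nu(|x|>s_0+1)\lesssim t^{-3.95}$. In case (b), this follows by testing with $(|x|-s_0)_+$. In case (a), note that $e^{s_0/2}\kappa(s_0-x)=\min(e^{x/2},e^{s_0-x/2})$. Admissibility of $\nu$ and $\int e^{x/2}\dd m=1$ then give
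\[
\tfrac12\nu(x>s_0+1)\le1-e^{s_0/2}(\kappa*\nu)(s_0)
\le\int_{x>s_0}e^{x/2}\dd m+\varepsilon e^{s_0}.
\]
The left tail is treated in the same way.

Now apply \eqref{eq:test} to $e^{i\tau x}$ times a smooth cutoff that equals $1$ for $|x|\le s_0+1$ and $0$ for $|x|\ge s_0+2$. This gives
\begin{equation}\label{eq:crude}
|\widehat\nu(\tau)-\widehat m(\tau)|\lesssim(1+\tau^2)t^{-3.95}.
\end{equation}

\step{Step 2: Linearization.}
By \eqref{eq:crude}, $\nu\ne0$. Neither $\widehat\nu$ nor $\widehat m$ vanishes, the first by infinite divisibility and the second because $p<1/2$. Let $D=\log\widehat\nu-\log\widehat m$, with continuous logarithms that are real at zero.

Let $\omega\in\{0,2\pi t\}$ and $|\tau|\le\ell$. By \eqref{eq:mhat} and \eqref{eq:crude}, $|\widehat\nu/\widehat m-1|\lesssim(1+\omega^2)t^{-3.8}$ at $\omega+\tau$. Expanding the logarithm and using \eqref{eq:mhat} again, we get
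\begin{equation}\label{eq:lin}
D(\omega+\tau)=2\pi ij_\omega+\beta^{-n}e^{-i\omega nx_0}e^{\tau^2/2}(\widehat\nu-\widehat m)(\omega+\tau)+O\{(1+\omega^2)t^{-4.7}\}.
\end{equation}
Here $j_0=0$, and $j:=j_{2\pi t}$ is an integer, which by continuity does not depend on $\tau$.

In particular, $\log\widehat\nu$ is bounded on $[-1,1]$. The square root of the modulus of a L\'evy exponent is subadditive, so $|\log\widehat\nu(\tau)|\lesssim1+\tau^2$ on $\Rset$. Also $|\log\widehat m(\tau)|\lesssim t^2+t|\tau|$. Hence
\begin{equation}\label{eq:growth}
|D(\omega+\tau)|+|j|\lesssim t^2(1+\tau^2)\qquad(\tau\in\Rset).
\end{equation}

For a Schwartz function $\varphi(x)=\int\widetilde\varphi(\tau)e^{i\tau x}\dd\tau$, put $\mathcal L[\varphi]=\int\widetilde\varphi D\dd\tau$. This is real when $\varphi$ is real. Let $\gamma(x)=e^{-x^2/402}$ and $f(x)=x^r\gamma(x)$, with $r\in\{0,\ldots,4\}$. Then $\widetilde f$ is a polynomial times $e^{-201\tau^2/2}$, and $\mathcal L[e^{i\omega x}f]=\int\widetilde f(\tau)D(\omega+\tau)\dd\tau$.

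Insert \eqref{eq:lin} into this integral. Since $e^{-100\ell^2}=t^{-10}$, by \eqref{eq:growth} the range $|\tau|>\ell$ contributes $O(t^{-5})$, both for $D$ and for the two main terms of \eqref{eq:lin}. Furthermore, $\widetilde f(\tau)e^{\tau^2/2}=\widetilde f_1(\tau)$, where $f_1$ is a fixed polynomial times $e^{-x^2/400}$. The second main term thus integrates to a bounded multiple of $\int e^{i\omega x}f_1\dd(\nu-m)$, which is $O\{(1+\omega^2)\varepsilon\}$ by \eqref{eq:test}.

Write $\varepsilon_1=\varepsilon+t^{-4.7}$, $y=tx$ and $S(y)=\sin(2\pi y)/(2\pi)$. Taking real and imaginary parts, we have shown that
\begin{equation}\label{eq:L}
\begin{gathered}
\mathcal L[\gamma y^r]=O(t^r\varepsilon_1),\qquad
\mathcal L[\gamma\,(1-\cos2\pi y)]=O(t^2\varepsilon_1),\\
\mathcal L[\gamma S(y)]=j+O(t^2\varepsilon_1),\qquad
\mathcal L[\gamma yS(y)]=O(t^3\varepsilon_1).
\end{gathered}
\end{equation}

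\step{Step 3: Two nonnegative test functions.}
Put $q(y)=y^2-y$, and consider
\[
q+(1-2y)S\qquad\text{and}\qquad q^2-q-(1-2y)S .
\]
Both functions vanish, together with their first derivatives, at $y=0$ and $y=1$. Both are positive at every other integer, where $q\ge2$, and for all large $|y|$. By compactness there is an absolute constant $C_2$ such that
\begin{align*}
\varphi_1&=\gamma\,\{q+(1-2y)S+C_2(1-\cos2\pi y)\},\\
\varphi_2&=\gamma\,\{q^2-q-(1-2y)S+C_2(1-\cos2\pi y)\}
\end{align*}
are nonnegative on $\Rset$. By \eqref{eq:L},
\begin{equation}\label{eq:two}
\mathcal L[\varphi_1]=j+O(t^3\varepsilon_1),\qquad\mathcal L[\varphi_2]=-j+O(t^4\varepsilon_1).
\end{equation}

\step{Step 4: The contradiction.}
Let $\sigma_\nu^2$ and $\Pi_\nu$ be the Gaussian variance and the L\'evy measure of $\nu/\nu(\Rset)$. Put $\bar p=p/(1-p)$. We use the L\'evy--Khintchine formula for $\log\widehat\nu$ and the series of $\log(1+\bar pe^{i\tau/t})$ for $\log\widehat m$. Since $\varphi_i(0)=\varphi_i'(0)=0$, these give
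\[
\mathcal L[\varphi_i]=\tfrac12\sigma_\nu^2\varphi_i''(0)+\int\varphi_i\dd\Pi_\nu
+n\sum_{k\ge1}\frac{(-\bar p)^k}k\,\varphi_i(k/t)\qquad(i=1,2).
\]
The first two terms are nonnegative. Moreover, $\varphi_i(1/t)=0$, $\varphi_i(2/t)=2\gamma(2/t)$ and $\varphi_i(k/t)\le k^4$. The last term therefore equals $n\bar p^2\gamma(2/t)+O(n\bar p^3)$. This is at least $1/(2t)$, because $np^2=1/t$.

Comparison with \eqref{eq:two} gives, for an absolute constant $C$,
\[
\frac1t\Bigl(\frac12-Ct^4\varepsilon_1\Bigr)\le j\le Ct^4\varepsilon_1,\qquad t^4\varepsilon_1=c+t^{-0.7}.
\]
If $c$ is small and $n$ is large, then $0<j<1$. This is impossible, since $j$ is an integer. Hence neither (a) nor (b) can hold.
\end{proof}

\end{document}
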